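\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bE{\mathbb E}\def\bP{\mathbb P}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cU{\mathcal U}
\def\sF{\mathscr F}\def\sG{\mathscr G}
\def\ve{\vec e}\def\re{\mathrm e}\def\eps{\varepsilon}

\begin{document}

\title{A central limit theorem for random surfaces\\ with arbitrary even convex potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract} We study real-valued random surfaces on $\bZ^d$, $d\ge2$, with an even convex nearest-neighbour potential. The potential need not be smooth or strictly convex, and it may take the value $+\infty$. We prove that, at every admissible slope, the fluctuations of the surface converge to a non-degenerate Gaussian free field. The surface is localized for $d\ge3$, and for $d=2$ its increments are asymptotically normal with logarithmic variance. The result covers uniformly distributed Lipschitz functions. The proof homogenizes an environment process built from the surface modulo constants, and uses a Poincar\'e inequality in the environment variables in place of ellipticity.

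\section{Introduction and main result}

A random surface with potential $V$ is a random function $\phi:\bZ^d\to\bR$ with formal density $\exp(-\sum_eV(\nabla_e\phi))$. Its large-scale fluctuations are expected to be Gaussian for very general $V$. Brascamp, Lieb and Lebowitz \cite{BLL75} proved variance bounds for uniformly convex $V$ and raised the question of other potentials, the hard-core one in particular. For $0<c\le V''\le C$, convergence to the Gaussian free field was established in \cite{NS97} and \cite{GOS01}, and in planar domains in \cite{M11}. Sheffield \cite{S05} constructed a unique phase of each slope for general convex potentials, and listed its convergence to the Gaussian free field among the open problems in \cite[Chapter 10]{S05}.

The results known to us for degenerate convex potentials need additional structure. The Gaussian limit is proved in \cite{AT21} for a class of potentials with $V''\ge c$. At zero slope it is proved for certain $V$ such that $\re^{-V}$ is a mixture of Gaussians \cite{BS11,Y19}, including $V(t)=|t|$ \cite{AW23}. Upper bounds on the variance are obtained at zero slope in \cite{MP22} when $V''>0$ almost everywhere, in \cite{D24} for a class of potentials of polynomial growth, and in \cite{Se24} under a lower bound on $V'$. For the hard-core potential at zero slope, a logarithmic lower bound in $d=2$ is proved in \cite{MiP15}.

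We treat all even convex potentials, all slopes and all $d\ge2$. The strategy comes from the work of Xu \cite{X15} on stochastic heat equations in random environment. There a field is regarded, modulo constant shifts, as an infinite-dimensional environment, and the limiting variance comes from a corrector problem of Kipnis--Varadhan type \cite{KV86}. The terms which the Dirichlet form does not control directly are estimated by centring them in the field variables and applying a Poincar\'e inequality in those variables. We use this last device to control the gradient of a function across edges whose conductance is nearly zero (Proposition \ref{coercivity}).

Several other ingredients are borrowed. The link between covariances and homogenization is due to \cite{HS94,NS97}. We regularize the surface by Gaussian convolution, as in the Polchinski flow (see \cite{BBD24}), and analyse the result by the cluster swapping of \cite[Chapter 8]{S05}. Lemma \ref{sparse} uses the Pr\'ekopa--Leindler inequality in the manner of \cite{BL00}. That the motion of an environment can compensate for vanishing conductances was exploited, in a dynamical form, in \cite{MO16,BR18,D24}.

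We now fix the notation. Let $d\ge2$, let $\ve_1,\dots,\ve_d$ be the unit vectors, and let $Q_r=[-r,r]^d\cap\bZ^d$. Distances in $\bZ^d$ are taken in the $\ell^1$ norm. For an edge $e=\{x,z\}$ we write $\nabla_e\phi=\phi_z-\phi_x$; the orientation will not matter. Let $\Omega=\bR^{\bZ^d}/\bR$ be the space of surfaces modulo constants, with shifts $(\tau_x\phi)_z=\phi_{x+z}$. For finite $\Lambda$, let $\sF^\Lambda$ be the $\sigma$-field generated by the differences $\phi_x-\phi_z$ with $x,z\notin\Lambda$. On the potential we assume the following. \vspace{0.5em}\\
\textbf{(A1)} $V:\bR\to[0,\infty]$ is even, convex and finite near $0$, with $V(0)=0$ and $V(t)\to\infty$ as $|t|\to\infty$. \vspace{0.5em}\\
Put $b=\sup\{t:V(t)<\infty\}\in(0,\infty]$. Let $\mu$ be a probability measure on $\Omega$ with the next two properties. \vspace{0.5em}\\
\textbf{(A2)} For each finite $\Lambda$, given $\sF^\Lambda$, the heights in $\Lambda$ have a density proportional to $\exp(-\sum_{e\cap\Lambda\ne\emptyset}V(\nabla_e\phi))$. \vspace{0.5em}\\
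\textbf{(A3)} $\mu$ is shift invariant, and $\bigcap_\Lambda\sF^\Lambda$ is $\mu$-trivial. \vspace{0.5em}\\
Under \textbf{(A1)}, for every slope in $(-b,b)^d$ the ergodic gradient Gibbs measure of that slope and of minimal free energy exists, is unique and is extremal \cite[Sects. 8.6, 8.7]{S05}. It therefore satisfies \textbf{(A2)} and \textbf{(A3)}. This existence result plays no role in the proofs.

A \emph{test function} is a finitely supported $f:\bZ^d\to\bR$ with $\sum_xf(x)=0$. We put $\phi(f)=\sum_xf(x)\phi_x$ and $\hat f(k)=\sum_x\re^{-ik\cdot x}f(x)$. For a positive definite matrix $a$, let
$$\|f\|_a^2=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\frac{|\hat f(k)|^2}{k\cdot ak}\,dk .$$

\begin{thm}\label{clt}
Under \textbf{(A1)} to \textbf{(A3)}, there are a symmetric positive definite matrix $a$ and a constant $C$ with the following properties.
\begin{enumerate}
\item[(i)] $\Var\phi(f)\le C\|f\|_a^2$ for every test function $f$.
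\item[(ii)] If $f_n$ are test functions with $\|f_n\|_a=1$ and $\|f_n\|_{\ell^2}\to0$, then $\phi(f_n)-\bE\phi(f_n)$ converges to the standard normal law, in distribution and with all moments.
\end{enumerate}
\end{thm}

The matrix $a$ is given by the variational formula \eqref{stiffness}. Particular choices of $f_n$ give the following.

\begin{cor}\label{gff}
Assume \textbf{(A1)} to \textbf{(A3)}, and put $\bar\phi_x=\phi_x-\phi_0-\bE[\phi_x-\phi_0]$.
\begin{enumerate}
\item[(i)] Jointly for any finite family of $g\in C_c^\infty(\bR^d;\bR^d)$, the variables
$$N^{-d/2}\sum_{x\in\bZ^d}\sum_{j=1}^dg_j(x/N)\,(\bar\phi_{x+\ve_j}-\bar\phi_x)$$
converge in law, as $N\to\infty$, to the centred Gaussian field with variance $(2\pi)^{-d}\int_{\bR^d}|k\cdot\hat g(k)|^2(k\cdot ak)^{-1}dk$. This is the gradient of the Gaussian free field with covariance $(-\nabla\cdot a\nabla)^{-1}$.
\item[(ii)] If $d=2$, then $\Var\bar\phi_x\sim(\pi\sqrt{\det a})^{-1}\log|x|$ as $|x|\to\infty$, and $\bar\phi_x/(\Var\bar\phi_x)^{1/2}$ converges to the standard normal law.
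\item[(iii)] If $d\ge3$, then $\sup_x\Var\bar\phi_x<\infty$.
\end{enumerate}
\end{cor}

\begin{rem}
The theorem concerns infinite-volume measures and gives no rate of convergence. Log-concavity is used throughout, so the method says nothing about non-convex potentials or integer-valued heights.
\end{rem}

In Sect. 2 we construct the environment, a smoothed surface whose Hessian is the Laplacian of a field of random conductances, and bound variances by the associated Dirichlet form. In Sect. 3 we homogenize this form and prove Theorem \ref{clt}. We first give two examples.

\begin{eg}
Let $V=0$ on $[-1,1]$ and $V=\infty$ elsewhere. Then $\phi$ is a uniformly distributed real Lipschitz function, the hammock model of \cite{BLL75}. Corollary \ref{gff} gives its Gaussian limit at every slope in $(-1,1)^d$, and its localization for all $d\ge3$.
\end{eg}

\begin{eg}
The potentials $|t|^p$, $p\ge1$, are covered at every slope. So is $(|t|-1)_+$, whose second derivative is concentrated on two points.
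\end{eg}

\section{The environment process}

We write $\bP$ and $\bE$ for probability and expectation with respect to $\mu$ and all auxiliary randomness. The constants $c,C>0$ may depend on $d$, $V$ and $\mu$.

By \textbf{(A3)} and backward martingale convergence, each finite-dimensional marginal of $\mu$ is a weak limit of marginals of the densities in \textbf{(A2)}. Log-concavity is preserved by marginals and weak limits \cite{B74}, and the marginals of $\mu$ are absolutely continuous by \textbf{(A2)}. Hence for finite $\Lambda$ the law of $\phi|_\Lambda$ on $\bR^\Lambda/\bR$ has a log-concave density $m_\Lambda$. In particular, height differences have all moments.

Call a family of events $(B_e)$, indexed by edges, \emph{$\eps$-sparse} if $\bP(\bigcap_{e\in S}B_e)\le\eps^{|S|}$ for all finite $S$. The edgewise union of $m$ such families is $m\eps^{1/m}$-sparse. Indeed, there are $m^{|S|}$ ways to assign the edges of $S$ to the families, and in each of them some family receives at least $|S|/m$ edges.

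\begin{lem}\label{sparse}
For every $\eps>0$ there is $b'\in(0,b)$ such that the events $\{|\nabla_e\phi|>b'\}$ are $\eps$-sparse.
\end{lem}

\begin{proof}
Any finite $S$ contains $c|S|$ edges at mutual distance at least $4$. It thus suffices to treat edges $\{x_j,z_j\}$, $1\le j\le n$, which are separated in this way. Put $\eta_j=\phi_{x_j}-\phi_{z_j}$, and let $\omega^j\in\bR^{2d}/\bR$ be the heights at the neighbours of $x_j$. Given $\sF^{\{x_1,\dots,x_n\}}$, the $\eta_j$ are independent, and the law of $\eta_j$ depends only on $\omega^j$.

Suppose first that $b<\infty$, and let $h$ denote differential entropy. Conditioning decreases entropy, so $h(\eta_1,\dots,\eta_n)\ge\sum_jh(\eta_j\,|\,\omega^j)$. Each term is a difference of entropies of two log-concave densities, hence finite, and by shift invariance it takes one of at most $2d$ values. A log-concave density $\rho$ on $\bR^n$ satisfies $\sup\rho\le\re^{n-h(\rho)}$ \cite{BM11}. The density of $(\eta_j)$ is therefore at most $C^n$. Since $|\eta_j|\le b$, the probability in question is at most $(2C(b-b'))^n$.

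Suppose now that $b=\infty$. On $\bR^{2d}/\bR$, with any fixed norm, define the convex function
$$\Psi(\omega)=-\log\int_\bR\re^{-U_\omega(t)}dt,\qquad U_\omega(t)=\sum_{i=1}^{2d}V(t-\omega_i).$$
It is strictly convex. To see this, let $T$ be the increasing map which sends the normalized density $\re^{-U_\omega}$ to the normalized density $\re^{-U_{\omega'}}$, and let $\omega''=(\omega+\omega')/2$. Then
$$\re^{-\Psi(\omega'')}=\int\re^{-U_{\omega''}((t+T)/2)}\,\frac{1+T'}2\,dt\ge\int\re^{-(U_\omega(t)+U_{\omega'}(T))/2}\sqrt{T'}\,dt=\re^{-(\Psi(\omega)+\Psi(\omega'))/2}.$$
Equality forces $T(t)=t+t_*$, and forces $V$ to be affine between $t-\omega_i$ and $t+t_*-\omega_i'$ for all $t$ and $i$. As $V$ is not affine, this means that $\omega'-\omega$ is constant. Consequently
$$\kappa(\omega')=1\wedge\min_{|v|=1}\Big\{\tfrac12\Psi(\omega'+2v)+\tfrac12\Psi(\omega')-\Psi(\omega'+v)\Big\}>0 .$$
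If $\psi$ is convex with $\psi(0)=0$, then $\lambda\psi(s/\lambda)-\psi(s)\ge\frac12\psi(2s)-\psi(s)\ge\frac12\psi(2)-\psi(1)$ for $\lambda\le\frac12$ and $s\ge1$. Applying this along rays from $\omega'$, we get
\begin{equation}\label{deficit}
\lambda\Psi(\omega)+(1-\lambda)\Psi(\omega')-\Psi(\lambda\omega+(1-\lambda)\omega')\ge\kappa(\omega')\quad\text{if }|\omega-\omega'|\ge1/\lambda .
\end{equation}

Take $M\ge4$ and $\lambda=2/M$. Let $E=\{|\omega^j|>M\text{ for all }j\}$ and $G=\sum_j\kappa(\omega^j)\mathbf 1_{\{|\omega^j|\le M/2\}}$. Given $\sF^{Q_r}$ with $r$ large, the heights in $Q_r\setminus\{x_1,\dots,x_n\}$ have a density $\re^{-H}$ with $H-\sum_j\Psi(\omega^j)$ convex. By \eqref{deficit}, the Pr\'ekopa--Leindler inequality with weights $\lambda$ and $1-\lambda$ applies to $\mathbf 1_E\re^{-H}$ and $\re^{G-H}$, with majorant $\re^{-H}$. It gives
$$\bP(E\,|\,\sF^{Q_r})^\lambda\,\bE[\re^G\,|\,\sF^{Q_r}]^{1-\lambda}\le1 .$$
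We apply Jensen's inequality, let $r\to\infty$ and use \textbf{(A3)}. This yields $\bP(E)\le\exp(-M\,\bE G/4)$, which is at most $\eps^n$ for $M$ large, independently of $n$.

Finally choose $b'$ so that $\bP(|\eta_j|>b'\,|\,\omega^j)\le\eps$ whenever $|\omega^j|\le M$. Summing over the set of indices $j$ with $|\omega^j|>M$, we bound the probability in question by $(2\eps)^n$.
\end{proof}

Let $(Z_x)$ be independent standard Gaussian variables, independent of $\phi$. Fix $\eps_*$ with $4\eps_*^{1/4}\le1/(4d)$. Choose $b_0<b$ and $M$ such that the families $\{|\nabla_e\phi|>b_0\}$ and $\{\max_{x\in e}|Z_x|>M\}$ are $\eps_*$-sparse. Theorem \ref{clt} is unaffected, apart from a scalar factor in $a$, if we replace $\phi$ by $\phi/\theta$, $V$ by $V(\theta\,\cdot)$ and $b_0$ by $b_0/\theta$. Taking $\theta$ small, we assume from now on that
\begin{equation}\label{scale}
V\text{ is finite and }\frac{\eps_*}{4M}\text{-Lipschitz on }[-b_0-4M,\,b_0+4M].
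\end{equation}

\begin{defn}
The \emph{environment} is $Y=\phi+Z\in\Omega$. Let $\sG_\Lambda$ and $\sG^\Lambda$ be the $\sigma$-fields generated by the differences of $Y$ inside and outside $\Lambda$, respectively. When $\Lambda$ is a cube or $\bZ^d$, put
$$s^\Lambda_x=\bE[Z_x\,|\,\sG_\Lambda],\qquad K^\Lambda_{xz}=\Cov(Z_x,Z_z\,|\,\sG_\Lambda),\qquad x,z\in\Lambda,$$
and extend $K^\Lambda$ by zero. We omit $\Lambda$ when it is $\bZ^d$, and write $K_e=K_{xz}$ for $e=\{x,z\}$.
\end{defn}

The independent fields $\phi$ and $Z$ are tail trivial, so $\bigcap_\Lambda\sG^\Lambda$ is trivial. In particular each $\tau_{\ve_j}$ is ergodic for the law of $Y$.

For a cube $\Lambda$, the density $q_\Lambda$ of $Y|_\Lambda$ is the convolution of $m_\Lambda$ with the standard Gaussian density $\gamma$. It is smooth, positive and log-concave. Given $\sG_\Lambda$, the vector $Z|_\Lambda$ has a log-concave density proportional to $m_\Lambda(Y-Z)\gamma(Z)$. Differentiating the convolution gives
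\begin{equation}\label{hessian}
-\nabla\log q_\Lambda=s^\Lambda,\qquad-\nabla^2\log q_\Lambda=I-K^\Lambda\quad\text{on }\bR^\Lambda .
\end{equation}
Hence $0\le K^\Lambda\le I$ as matrices. Since $q_\Lambda$ depends only on differences, the rows of $K^\Lambda$ indexed by $\Lambda$ sum to $1$. The next proposition shows that $K$ is a field of conductances.

\begin{prop}\label{conductances}
The matrix $K$ is symmetric and shift covariant, and $0\le K\le I$ on $\ell^2(\bZ^d)$. Moreover,
$$K_{xz}\ge0,\qquad\sum_zK_{xz}=1,\qquad\bE K_{xz}\le C\re^{-c|x-z|},\qquad\lim_{r\to\infty}\sum_z\bE|K^{Q_r}_{xz}-K_{xz}|=0 .$$
\end{prop}

\begin{proof}
Let $\Lambda$ be a cube or $\bZ^d$, and let $Z'$ be a conditionally independent copy of $Z|_\Lambda$ given $\sG_\Lambda$. Fix a representative of $Y$ on $\Lambda$ and put $\phi=Y-Z$, $\phi'=Y-Z'$ and $\Delta=Z-Z'$. Then $K^\Lambda_{xz}=\frac12\bE[\Delta_x\Delta_z\,|\,\sG_\Lambda]$. Call a finite set $A\subset\Lambda$ interior if all its neighbours lie in $\Lambda$. For such $A$, by \textbf{(A2)} and Bayes' formula, the density of $\phi|_A$ given $\sG_\Lambda$ and $Z|_{\Lambda\setminus A}$ is proportional to
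\begin{equation}\label{posterior}
\exp\Big(-\sum_{e\cap A\ne\emptyset}V(\nabla_e\phi)-\frac12\sum_{x\in A}(\phi_x-Y_x)^2\Big).
\end{equation}

For an edge $e=\{x,z\}$ in $\Lambda$ put
$$w_e=\re^{-V(\phi_x-\phi_z)-V(\phi'_x-\phi'_z)},\qquad\tilde w_e=\re^{-V(\phi'_x-\phi_z)-V(\phi_x-\phi'_z)} .$$
With independent uniform variables $\upsilon_e\in(0,1)$, declare $e$ \emph{open} if $\upsilon_e\le1-\tilde w_e/w_e$. If $\Delta_x\Delta_z\le0$, convexity gives $\tilde w_e\ge w_e$. So $\Delta$ has constant sign on each open cluster.

In the joint density, an open edge has weight $(w_e-\tilde w_e)_+$ and a closed edge has weight $w_e\wedge\tilde w_e$. Both weights are unchanged when $\phi$ and $\phi'$ are exchanged at both endpoints. The second is also unchanged when they are exchanged at one endpoint. Thus, on the event that the open cluster $C_x$ of $x$ equals a given interior set $A$, exchanging $\phi$ and $\phi'$ on $A$ preserves the conditional law. It reverses the sign of $\Delta_x\Delta_z$ for $z\notin A$. Therefore
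\begin{equation}\label{swap}
K^\Lambda_{xz}=\tfrac12\bE\big[\Delta_x\Delta_z\,\mathbf 1\{z\in C_x\text{ or }C_x\text{ is not interior}\}\,\big|\,\sG_\Lambda\big].
\end{equation}

Suppose that $|\nabla_e\phi|\le b_0$ and that $|Z|,|Z'|\le M$ at both endpoints of $e$. By \eqref{scale} we have $\tilde w_e/w_e\ge\re^{-\eps_*}$, so $e$ can be open only if $\upsilon_e\le\eps_*$. Since $Z'$ has the same law as $Z|_\Lambda$, the events $\{e\text{ is open}\}$ are covered by four $\eps_*$-sparse families. Counting paths, we find
\begin{equation}\label{cluster}
\bP(C_x\text{ reaches distance }n\text{ from }x)\le2^{-n}.
\end{equation}
For $\Lambda=\bZ^d$ all clusters are finite, and \eqref{swap} becomes
\begin{equation}\label{representation}
K_{xz}=\tfrac12\bE\big[|\Delta_x\Delta_z|\,\mathbf 1\{z\in C_x\}\,\big|\,\sG\big].
\end{equation}
This proves positivity and, by the Cauchy--Schwarz inequality, the exponential bound. In the same way $\bE|K^{Q_r}_{xz}|\le C\re^{-c|x-z|}$, uniformly in $r$, $x\in Q_{r/2}$ and $z$. By martingale convergence $K^{Q_r}_{xz}\to K_{xz}$ almost surely and in $L^1$. Dominated convergence gives the last assertion, and the remaining ones are inherited from $K^{Q_r}$.
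\end{proof}

We need two lower bounds on the nearest-neighbour conductances. The first shows that they control the total conductance $K(A,A^c)=\sum_{x\in A,z\notin A}K_{xz}$ out of a finite set $A$. We write $\partial A$ for the set of edges with exactly one endpoint in $A$.

\begin{lem}\label{cut}
There are $\sG$-measurable $W_e\ge0$, with $\sup_e\bE W_e^q<\infty$ for every $q\ge1$, such that $K(A,A^c)\le\sum_{e\in\partial A}K_e^{1/6}W_e^{5/6}$ for all finite $A$.
\end{lem}

\begin{proof}
For $e=\{x,z\}$ put $M_e=\sum_{y\in C_x}|\Delta_y|$. This has all moments by \eqref{cluster}. A cluster meeting both $A$ and $A^c$ contains an open edge of $\partial A$. So \eqref{representation} and H\"older's inequality give
$$K(A,A^c)\le\frac12\sum_{e\in\partial A}\bE\big[M_e^2\mathbf 1_{\{e\text{ open}\}}\,\big|\,\sG\big]\le\sum_{e\in\partial A}K_e^{1/6}W_e^{5/6},$$
where $W_e=\bE[M_e^{12/5}|\Delta_x\Delta_z|^{-1/5}\,|\,\sG]$.

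Given $\sG$, the law of $Z_x$ is log-concave, being the limit of its laws given $\sG_{Q_r}$. Hence $\Delta_x$ is conditionally log-concave with variance $2K_{xx}$, and its density is at most $CK_{xx}^{-1/2}$. It follows that $\bE[|\Delta_x|^{-3/5}\,|\,\sG]\le CK_{xx}^{-3/10}$. By H\"older's inequality it remains to check that $1/K_{xx}$ has all moments. Let $R$ be the least integer with $\sum_{z\in x+Q_R}K_{xz}\ge\frac12$. It has exponential tails by Proposition \ref{conductances}. As $0\le K\le I$, we have $K_{xx}\ge\sum_zK_{xz}^2\ge1/(4|Q_R|)$.
\end{proof}

The second bound shows that edges of small conductance are rare.

\begin{lem}\label{good}
For every large integer $R$ there are events $B_e$ and a constant $c_R>0$ such that $K_e\ge c_R\,\bP(B_e^c\,|\,\sG)^2$, and
$$\bP\Big(\bigcap_{e\in S}B_e\Big)\le\re^{-cR|S|}$$
whenever the edges of $S$ are at mutual distance more than $3R$. Here $c$ does not depend on $R$.
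\end{lem}

\begin{proof}
Fix $\delta\in(0,b/2)$ and $t_0>2\delta$ with $V(t_0-2\delta)\ge V(2\delta)+1$. For $e=\{x,z\}$ let $D=\{y:|y-x|<R\}$. Let $B_e$ be the event that one of the following occurs.
\begin{enumerate}
\item[(a)] Some edge meeting $D$ has $|\nabla\phi|>b_1$.
\item[(b)] Some $y\in D$ has $|Z_y|>\sqrt R$.
\item[(c)] (Only if $b<\infty$.) For some $y$ with $|y-x|=R$, more than half of the edges of a fixed shortest path from $x$ to $y$ have $|\nabla\phi|>b_2$.
\end{enumerate}
By Lemma \ref{sparse} we can choose $b_2<b$ so that $\{|\nabla_e\phi|>b_2\}$ is $\frac1{16}$-sparse, and $b_1=b_1(R)<b$ so that $\{|\nabla_e\phi|>b_1\}$ is $\re^{-R}$-sparse. For separated $S$, the probabilities that (a), (b) or (c) occurs at every $e\in S$ are at most the $|S|$-th powers of $CR^d\re^{-R}$, $CR^d\re^{-R/2}$ and $CR^d2^{-R}$, respectively. This gives the second assertion.

For $R$ large there is $b_3=b_3(R)<b$ such that, on $B_e^c$,
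\begin{equation}\label{cone}
|\phi_y-Y_x-t|\le b_3(R-1)\quad\text{for }|y-x|=R,\ t\in\{0,t_0\}.
\end{equation}
If $b=\infty$ this follows from the failure of (a) and (b). If $b<\infty$, the left side is at most $R(b+b_2)/2+\sqrt R+t_0$, and we take $b_3=(3b+b_2)/4$.

Fix $t\in\{0,t_0\}$, and let $F_t$ be the event that both $\phi_x$ and $\phi_z$ are within $\delta$ of $Y_x+t$. Condition on $\sG$ and $Z|_{D^c}$. Write the density \eqref{posterior} of $\phi|_D$ as a multiple of $\re^{-U}$, where $U\ge0$ is convex. Let $O\subset\bR^D$ be the set on which $B_e^c$ holds, and suppose that it is not empty. Take an element of $O$, and truncate its value at each $y$ to the interval with centre $Y_x+t$ and radius $b_3(|y-x|-1)_+$. Call the result $\psi^*$. By \eqref{cone} the truncation would not alter the boundary values. So the gradients of $\psi^*$ on edges meeting $D$ are at most $b_1\vee b_3<b$ in absolute value. Also $\psi^*_x=\psi^*_z=Y_x+t$.

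Consequently there is a deterministic $C_R>\delta$ such that $U(\psi^*)\le C_R$ and $\|\psi-\psi^*\|_\infty\le C_R$ for all $\psi\in O$. With $\lambda=\delta/C_R$, the map $\psi\mapsto(1-\lambda)\psi^*+\lambda\psi$ sends $O$ into $F_t$. It has Jacobian $\lambda^{|D|}$ and increases $U$ by at most $C_R$. Changing variables and then averaging over $Z|_{D^c}$, we get
$$\bP(F_t\,|\,\sG)\ge\lambda^{|D|}\re^{-C_R}\,\bP(B_e^c\,|\,\sG).$$
If $\phi\in F_0$ and $\phi'\in F_{t_0}$, then $|\Delta_x|,|\Delta_z|\ge t_0-2\delta$, and $e$ is open with probability at least $1-\re^{-2}$. The two copies are independent given $\sG$, so \eqref{representation} gives the first assertion.
\end{proof}

We turn to the Dirichlet forms. Let $\cC$ be the class of smooth functions of finitely many differences of $Y$ which are bounded together with all their derivatives. Write $\partial_x=\partial/\partial Y_x$ and $|\partial G|^2=\sum_x|\partial_xG|^2$. Gaussian integration by parts in $Z_x$ gives $\bE[\partial_xG]=\bE[s_xG]$ on $\cC$, so $\partial$ is closable. Let $\cD$ be the completion of $\cC$ in the norm $\bE[|G|^2+|\partial G|^2]^{1/2}$.

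A log-concave probability measure on $\bR^n$ has Poincar\'e constant at most a universal multiple of the trace of its covariance matrix \cite{KLS95,B99}. For a cube $Q$, the law of $Y|_Q$ given $\sG^Q$ is log-concave, again by martingale convergence; here heights are measured from a site outside $Q$. Let $T_Q$ be the trace of its covariance matrix. Then
\begin{equation}\label{poincare}
\Var(G\,|\,\sG^Q)\le C\,T_Q\,\bE\big[|\partial G|^2\,\big|\,\sG^Q\big],\qquad G\in\cD .
\end{equation}
By tail triviality it follows that $\partial G=0$ only if $G$ is constant.

Let $\cU$ be the Hilbert space of real families $u=(u_x)$ with $u_x\in\cD$ and $\sum_x\bE[u_x^2+|\partial u_x|^2]<\infty$. Finitely supported families with entries in $\cC$ are dense in $\cU$. With $\langle\cdot,\cdot\rangle$ the inner product of $\ell^2(\bZ^d)$, define
$$\cE(u)=\sum_x\bE|\partial u_x|^2+\bE\langle u,(I-K)u\rangle=\sum_x\bE\Big[|\partial u_x|^2+\frac12\sum_zK_{xz}(u_z-u_x)^2\Big].$$
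For $u$ in the dense class, put $\delta u=\sum_x(s_xu_x-\partial_xu_x)$. Then
\begin{equation}\label{bochner}
\bE[G\,\delta u]=\bE\langle\partial G,u\rangle\ \ (G\in\cD),\qquad\bE(\delta u)^2=\sum_{x,z}\bE[\partial_xu_z\,\partial_zu_x]+\bE\langle u,(I-K)u\rangle .
\end{equation}
With $s^{Q_r}$ and $K^{Q_r}$ in place of $s$ and $K$, the second identity follows from \eqref{hessian} by integration by parts, and we then let $r\to\infty$. In particular $\bE(\delta u)^2\le\cE(u)$, so $\delta$ and \eqref{bochner} extend to $\cU$.

The next proposition is the upper bound in the Helffer--Sj\"ostrand formula. We derive it from the finite marginals, which avoids constructing the dynamics.

\begin{prop}\label{variance}
For every test function $f$, $\ \Var Y(f)\le\sup_{u\in\cU}\{2\bE\langle f,u\rangle-\cE(u)\}$.
\end{prop}

\begin{proof}
Let $F=Y(f)-\bE Y(f)$, and let $\Lambda=Q_r$ contain the support of $f$. Let $L_r=\sum_{x\in\Lambda}(\partial_x^2-s^\Lambda_x\partial_x)$, a self-adjoint operator on $L^2(\bR^\Lambda/\bR,q_\Lambda)$ with core $C_c^\infty$. For $\lambda>0$ put $v_r=(\lambda-L_r)^{-1}F$ and $u^r=\partial v_r$. The finite-dimensional version of \eqref{bochner} extends from the core to $v_r$. It shows that $u^r\in\cU$ and
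\begin{align*}
\bE\langle f,u^r\rangle&=\bE[(\lambda v_r-L_rv_r)(-L_rv_r)]\\
&=\lambda\bE\langle u^r,u^r\rangle+\sum_x\bE|\partial u^r_x|^2+\bE\langle u^r,(I-K^{Q_r})u^r\rangle .
\end{align*}
The resolvent equation also gives
$$\Var F=\lambda\bE[Fv_r]+\bE\langle f,u^r\rangle,\qquad\lambda^2\bE v_r^2+\lambda\bE|\partial v_r|^2\le\Var F .$$
So along a subsequence, $v_r\to v_\lambda$ weakly in $\cD$ and $u^r\to u$ weakly in $\cU$. The last two relations pass to the limit.

If $w$ is bounded and finitely supported, then $K^{Q_r}w\to Kw$ in $L^2(\bP;\ell^2)$ by Proposition \ref{conductances}. Since $\langle u^r,Au^r\rangle\ge2\langle u^r,Aw\rangle-\langle w,Aw\rangle$ for $A=I-K^{Q_r}\ge0$, we deduce that
$$\liminf_r\bE\langle u^r,(I-K^{Q_r})u^r\rangle\ge\bE\langle u,(I-K)u\rangle .$$
Therefore $\cE(u)\le\bE\langle f,u\rangle$, and
$$\Var F\le\bE[F\,\lambda v_\lambda]+2\bE\langle f,u\rangle-\cE(u).$$
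As $\lambda\downarrow0$, the centred variables $\lambda v_\lambda$ stay bounded in $L^2$ and their gradients tend to zero. Every weak limit point is a constant of mean zero. Hence $\bE[F\lambda v_\lambda]\to0$.
\end{proof}

For $k\in[-\pi,\pi]^d$ and complex-valued $g\in\cC$, put
$$\cE_k(g)=\bE\Big[|\partial g|^2+\frac12\sum_zK_{0z}\,|\re^{ik\cdot z}g\circ\tau_z-g|^2\Big].$$
Thus $\cE_0$ is the Dirichlet form of the \emph{environment process}: the field $Y$, evolving by its Langevin dynamics, seen from a particle which jumps at rates $K$. Only the forms will be used. For $u$ in the dense class put $g_k=\sum_x\re^{-ik\cdot x}u_x\circ\tau_{-x}$. By shift invariance and Parseval's identity,
\begin{equation}\label{bloch}
\cE(u)=\int\cE_k(g_k)\,\frac{dk}{(2\pi)^d},\qquad\bE\langle f,u\rangle=\int\overline{\hat f(k)}\;\bE g_k\,\frac{dk}{(2\pi)^d}.
\end{equation}

\section{Central limit theorem for $\phi(f)$}

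We have no moment bound on $1/K_e$. Nevertheless the two parts of the energy together control the gradient across every edge.

\begin{prop}\label{coercivity}
Let $u_x\in\cD$, $x\in\bZ^d$, be real or complex valued, and put
$$\mathfrak e=\sup_x\bE\Big[|\partial u_x|^2+\sum_zK_{xz}|u_z-u_x|^2\Big].$$
Then $\|\nabla_eu\|_{L^{3/2}(\bP)}\le C\mathfrak e^{1/2}$ for every edge $e$.
\end{prop}

\begin{proof}
By shift invariance it suffices to treat $e_0=\{0,\ve_j\}$. Let $r$ be large and $Q=Q_r$. A bar denotes conditional expectation given $\sG^Q$. By the surface of $Q$ we mean $Q_r\setminus Q_{r-1}$. Fix a large $R$, and take the events $B_e$ of Lemma \ref{good}. Call an edge of $Q$ \emph{poor} if $\bP(B_e\,|\,\sG^Q)>\frac12$. A \emph{chain} is a sequence of edges of $Q$ in which consecutive edges lie on a common unit square. Let $A_r\in\sG^Q$ be the event that
\begin{enumerate}
\item[(a)] $\bar W_e\le r$ and $\overline{(\nabla_eY)^2}\le r$ for all edges $e$ meeting $Q$;
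\item[(b)] no chain of poor edges joins $e_0$ to the surface of $Q$.
\end{enumerate}

\emph{Step 1: $\bP(A_r^c)\le C_qr^{-q}$ for every $q$.} For (a) this follows from the inequalities of Markov and Jensen. Suppose that (b) fails. From the chain we extract edges $e^1=e_0,e^2,\dots$, where $e^{m+1}$ is the successor of the last edge of the chain within distance $3R$ of $e^m$. This gives $n=\lfloor r/(5R)\rfloor$ poor edges at mutual distance more than $3R$. There are at most $(CR^d)^n$ possible such sequences.

If $n$ given edges are all poor, then with conditional probability at least $\frac14$, at least $n/4$ of their events $B_e$ occur. By Lemma \ref{good}, (b) therefore fails with probability at most
$$(CR^d)^n\cdot4\cdot2^n\re^{-cRn/4}\le4\cdot2^{-n},$$
provided $R$ was chosen large enough.

\emph{Step 2: on $A_r$ the endpoints of $e_0$ are well connected.} Call $e$ \emph{strong} if $\bar K_e\ge r^{-7(d+2)}$. By Lemma \ref{good} and Jensen's inequality, an edge which is not poor has $\bar K_e\ge c_R/4$, and so is strong.

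Let $\emptyset\ne A\subset Q$ and $s(A)=\sum_{x\in A}s_x$. Let $\Gamma\in\cC$ be $\sG^Q$-measurable. Applying \eqref{bochner} to the family $\Gamma\mathbf 1_A$, for which $\delta(\Gamma\mathbf 1_A)=\Gamma s(A)$, and varying $\Gamma$, we obtain
$$\overline{s(A)^2}=\overline{K(A,A^c)},\qquad\big|\overline{s(A)\nabla_eY}\big|=1\quad\text{for }e\in\partial A .$$
Combine the Cauchy--Schwarz inequality with (a), Lemma \ref{cut} and H\"older's inequality. On $A_r$ this gives
$$r^{-1}\le\overline{K(A,A^c)}\le\sum_{e\in\partial A}\bar K_e^{1/6}\,\bar W_e^{5/6}\le Cr^{d+1}\max_{e\in\partial A}\bar K_e^{1/6}.$$
So $\partial A$ contains a strong edge. It follows that every cluster of strong edges in $Q$ reaches the surface of $Q$.

Suppose that $0$ and $\ve_j$ lie in different clusters. Let $A$ be the connected component of $\ve_j$ in the complement, within $Q$, of the cluster of $0$. Both $A$ and $Q\setminus A$ are connected, and both meet the surface of $Q$. The edges between them are not strong, hence are poor. They include $e_0$, and they include an edge of the surface, because the surface is connected for $d\ge2$. They form a minimal cutset of $Q$. Since unit squares generate the cycle space of $Q$, any two of them are joined by a chain within the cutset \cite[Lemma 1]{T13}. This contradicts (b). Thus on $A_r$ a $\sG^Q$-measurable path of strong edges in $Q$ joins $0$ to $\ve_j$.

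\emph{Step 3: the Poincar\'e inequality.} By (a), $T_Q\le Cr^{d+3}$ on $A_r$. Let $e$ be an edge of $Q$ and $w=\nabla_eu$. As $\bar w$ is $\sG^Q$-measurable and $K_e\le1$,
$$\bar K_e|\bar w|^2\le2\,\overline{K_e|w|^2}+2\Var(w\,|\,\sG^Q).$$
If $e$ is strong, \eqref{poincare} therefore gives, on $A_r$,
$$\overline{|w|^2}=|\bar w|^2+\Var(w\,|\,\sG^Q)\le r^C\big(\overline{K_e|w|^2}+\overline{|\partial w|^2}\big).$$
Summing along the path of Step 2, we obtain $\bE[|\nabla_{e_0}u|^2\mathbf 1_{A_r}]\le r^C\mathfrak e$ for all $r\ge r_0$, with a larger $C$. Now decompose according to the first $r\ge r_0$ for which $A_r$ holds. By H\"older's inequality and Step 1,
$$\bE|\nabla_{e_0}u|^{3/2}\le(r_0^C\mathfrak e)^{3/4}+\sum_{r>r_0}(r^C\mathfrak e)^{3/4}\,\bP(A_{r-1}^c)^{1/4}\le C\mathfrak e^{3/4}.\qedhere$$
\end{proof}

We define the effective stiffness by the corrector problem
\begin{equation}\label{stiffness}
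\xi\cdot a\xi=\inf_{\chi\in\cC}\bE\Big[|\partial\chi|^2+\frac12\sum_zK_{0z}\,(\xi\cdot z+\chi\circ\tau_z-\chi)^2\Big],\qquad\xi\in\bR^d .
\end{equation}
This is finite by Proposition \ref{conductances}. It is the squared distance, in a Hilbert space, from a vector depending linearly on $\xi$ to a linear subspace. So it is a quadratic form in $\xi$. Since $\sum_zK_{0z}=1$, the infimum is unchanged if $\cC$ is replaced by $\cD$.

\begin{prop}\label{symbol}
The matrix $a$ is positive definite, and $|k|^2|\bE g|^2\le C\cE_k(g)$ for all $k$ and all $g\in\cC$. Moreover, for each $\eps>0$ there is $k_0>0$ such that
\begin{equation}\label{sharp}
(k\cdot ak)\,|\bE g|^2\le(1+\eps)\,\cE_k(g)\qquad\text{for }|k|\le k_0,\ g\in\cC .
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{coercivity} to $u_x=\xi\cdot x+\chi\circ\tau_x$, for which $\bE[u_{\ve_j}-u_0]=\xi_j$. This gives $|\xi|^2\le C\,\xi\cdot a\xi$. Apply it next to $u_x=\re^{ik\cdot x}g\circ\tau_x$, for which $\mathfrak e\le2\cE_k(g)$ and $\bE[u_{\ve_j}-u_0]=(\re^{ik_j}-1)\bE g$. This gives the second assertion.

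Suppose that \eqref{sharp} fails. Then there are $k_n\to0$ with $k_n/|k_n|\to\xi$, and $g_n\in\cC$, such that
$$\bE g_n=-i/|k_n|,\qquad\limsup_n\cE_{k_n}(g_n)\le(1+\eps)^{-1}\,\xi\cdot a\xi .$$
Put $A^n=\partial g_n$ and $c^n_z=\re^{ik_n\cdot z}g_n\circ\tau_z-g_n$. Let $T_z$ be the isometry of $L^2(\bP;\ell^2)$ given by $(T_zA)_y=A_{y-z}\circ\tau_z$. Then
$$\partial c^n_z=\re^{ik_n\cdot z}T_zA^n-A^n,\qquad c^n_{x+z}-c^n_x=\re^{ik_n\cdot x}c^n_z\circ\tau_x,\qquad\bE c^n_z\to\xi\cdot z .$$
The $A^n$ are bounded in $L^2(\bP;\ell^2)$. For each $z$, the $c^n_z$ are bounded in $L^{3/2}$ by Proposition \ref{coercivity}. We pass to weak limits along a subsequence, apply Mazur's lemma and take real parts. This produces real $A$ and $(c_z)$ with
\begin{gather}
c_{x+z}-c_x=c_z\circ\tau_x,\qquad\bE c_z=\xi\cdot z,\notag\\
\bE\Big[|A|^2+\frac12\sum_zK_{0z}c_z^2\Big]\le(1+\eps)^{-1}\,\xi\cdot a\xi ,\label{limit}
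\end{gather}
where the inequality follows from convexity and Fatou's lemma. Moreover, each $c_z$ is an $L^{3/2}$ limit of functions in $\cC$ whose gradients converge in $L^2(\bP;\ell^2)$ to $T_zA-A$.

We show that the pair $(A,c)$ can be approximated by competitors in \eqref{stiffness}. Put $\tilde c_z=c_z-\xi\cdot z$. The $L^1$ ergodic theorem, applied along each coordinate direction, gives $\bE|\tilde c_z|=o(|z|)$. Define
$$\chi_r=-\frac r{|Q_r|}\sum_{x\in Q_r}\tanh(\tilde c_x/r).$$
By the approximation property of $c_x$, we have $\chi_r\in\cD$ and
$$\partial\chi_r=\frac1{|Q_r|}\sum_{x\in Q_r}\tanh'(\tilde c_x/r)\,(A-T_xA).$$
As $r\to\infty$, the factor $\tanh'(\tilde c_x/r)$ tends to $1$ in probability, uniformly in $x\in Q_r$. The variables $|T_xA|^2$ are integrable and have a common law, so the factor may be replaced by $1$. Also $|Q_r|^{-1}\sum_{x\in Q_r}T_xA\to0$ in $L^2(\bP;\ell^2)$. Indeed, this holds by orthogonality when $A$ has finitely many non-zero coordinates, and in general by density. Hence $\partial\chi_r\to A$.

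For the spatial increments, the cocycle property gives
\begin{align*}
\chi_r\circ\tau_z-\chi_r={}&\frac r{|Q_r|}\sum_{x\in Q_r}\Big[\tanh\frac{\tilde c_z-\tilde c_x}r+\tanh\frac{\tilde c_x}r\Big]\\
&+\frac r{|Q_r|}\sum_x\big(\mathbf 1_{z+Q_r}(x)-\mathbf 1_{Q_r}(x)\big)\tanh\frac{\tilde c_z-\tilde c_x}r .
\end{align*}
The first term is bounded by $|\tilde c_z|$ and tends to $\tilde c_z$ in probability. The second is bounded by $C|z|$ and tends to $0$ in probability. Since $\bE\sum_zK_{0z}(c_z^2+|z|^2)<\infty$, dominated convergence applies. So the functional in \eqref{stiffness}, evaluated at $\chi_r$, converges to the left side of \eqref{limit}. As $\xi\cdot a\xi>0$, this contradicts the definition of $a$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{clt}]
By Proposition \ref{variance}, \eqref{bloch} and Proposition \ref{symbol}, for every $\eps>0$,
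\begin{equation}\label{upper}
\Var Y(f)\le(1+\eps)\|f\|_a^2+C_\eps\|f\|_{\ell^2}^2 .
\end{equation}
Since $\Var\phi(f)\le\Var Y(f)$ and $\|f\|_{\ell^2}\le C\|f\|_a$, this proves (i).

Let $f_n$ be as in (ii). As $\bE Z(f_n)^2=\|f_n\|_{\ell^2}^2\to0$, it suffices to treat $F_n=Y(f_n)-\bE Y(f_n)$. By \eqref{upper}, $\limsup\bE F_n^2\le1$.

Fix $\eps>0$. The orthogonal projection behind \eqref{stiffness} is linear in $\xi$, and $a$ is positive definite. We can therefore choose centred $\chi_1,\dots,\chi_d\in\cC$ such that, for every $\xi$, the functional in \eqref{stiffness} at $\sum_j\xi_j\chi_j$ is at most $(1+\eps)\,\xi\cdot a\xi$. Put $G_k=1+\sum_j(\re^{ik_j}-1)\chi_j$. Taylor's formula and the exponential bound on $\bE K_{0z}$ give
\begin{equation}\label{ansatz}
\cE_k(G_k)\le(1+\eps)\,k\cdot ak+C_\eps|k|^3,\qquad k\in[-\pi,\pi]^d .
\end{equation}

Define a real function $h_n\in\ell^2(\bZ^d)$ by $\hat h_n(k)=\hat f_n(k)\mathbf 1_{\{|k|\ge\rho_n\}}/(k\cdot ak)$. Here $\rho_n>0$ is chosen so small that $\langle f_n,h_n\rangle\to1$. Note that $\|\nabla h_n\|_{\ell^2}\le C$. Put
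$$u^n_x=h_n(x)+\sum_j\big(h_n(x+\ve_j)-h_n(x)\big)\,\chi_j\circ\tau_x .$$
Then $u^n\in\cU$, and \eqref{bloch} holds for it, by truncation of $h_n$, with $g_k=\hat h_n(k)G_k$. The probability measures $(2\pi)^{-d}|\hat f_n|^2(k\cdot ak)^{-1}dk$ concentrate at $k=0$, because $\|f_n\|_{\ell^2}\to0$. So \eqref{ansatz} gives $\limsup\cE(u^n)\le1+\eps$. Furthermore, almost surely,
$$\big|\langle f_n,u^n\rangle-\langle f_n,h_n\rangle\big|\le C\|f_n\|_{\ell^2}\|\nabla h_n\|_{\ell^2}\max_j\|\chi_j\|_\infty\longrightarrow0 .$$
Thus $\langle f_n,u^n\rangle\to1$ in $L^\infty(\bP)$. Since $\partial F_n=f_n$, \eqref{bochner} yields
$$\limsup_n\bE(F_n-\delta u^n)^2\le\limsup_n\big(\bE F_n^2-2\bE\langle f_n,u^n\rangle+\cE(u^n)\big)\le\eps .$$
For $t\in\bR$, \eqref{bochner} also gives $\bE[\re^{itF_n}\delta u^n]=it\,\bE[\re^{itF_n}\langle f_n,u^n\rangle]$. Hence
$$\limsup_n\big|\bE[F_n\re^{itF_n}]-it\,\bE\re^{itF_n}\big|\le\sqrt\eps .$$
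The number $\eps$ is arbitrary, and $(F_n)$ is bounded in $L^2$. So the characteristic function $\Phi$ of any subsequential limit satisfies $\Phi'(t)=-t\Phi(t)$, and the limit is standard normal.

Finally, the variables $\phi(f_n)-\bE\phi(f_n)$ are log-concave with bounded variance. They have uniformly exponential tails \cite{B74}, so all moments converge.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gff}]
The variable in (i) is $\phi(f_N)-\bE\phi(f_N)$, where
$$f_N(x)=N^{-d/2}\sum_j\big(g_j((x-\ve_j)/N)-g_j(x/N)\big).$$
We have $\|f_N\|_{\ell^2}\le C/N$. By Poisson summation, $N^{1-d/2}\hat f_N(k/N)\to-ik\cdot\hat g(k)$, and the left side is bounded by $C|k|(1+|k|)^{-d}$ on $N[-\pi,\pi]^d$. So $\|f_N\|_a^2$ converges to the stated variance. If this is positive we apply Theorem \ref{clt}(ii), and otherwise Theorem \ref{clt}(i). Joint convergence follows by linearity in $g$.

For (ii) and (iii) take $f=\mathbf 1_{\{x\}}-\mathbf 1_{\{0\}}$, so that $\|f\|_{\ell^2}^2=2$ and
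$$\|f\|_a^2=\int_{[-\pi,\pi]^d}\frac{2(1-\cos k\cdot x)}{k\cdot ak}\,\frac{dk}{(2\pi)^d}.$$
This is bounded if $d\ge3$, and asymptotic to $(\pi\sqrt{\det a})^{-1}\log|x|$ if $d=2$. Apply Theorem \ref{clt} to $f/\|f\|_a$.
\end{proof}

\begin{rem}
In terms of the original heights, before the rescaling \eqref{scale}, the matrix in Theorem \ref{clt} is $\theta^{-2}$ times the matrix \eqref{stiffness}. The conductances $K$ depend on the auxiliary parameter $\theta$, but this product does not, since it is determined by the limit law.
\end{rem}

\end{document}
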